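\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{convention}[theorem]{Convention}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Cp}{\mathbb{H}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\avg}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\rk}{\operatorname{rk}}
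\newcommand{\ran}{\operatorname{ran}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Im}{\operatorname{Im}}

\title{\bf Absolutely continuous spectrum on surface groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the adjacency operator of the fundamental group of a closed orientable surface of genus $g\ge2$, with its standard generators. We prove that its spectrum is purely absolutely continuous. The density of states is continuous, and it is real analytic wherever it is positive. The same holds for arbitrary non-zero Hermitian hopping amplitudes, and for the regular hyperbolic tessellations $\{p,q\}$ with $q\ge8$ dividing $p$. Cutting the surface along a closed curve leads to a self-consistent equation for functions on the circle. We control its solution up to the real axis by the Perron--Frobenius method that Ajanki, Erd\H{o}s and Kr\"uger developed for the quadratic vector equation.
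\end{abstract}

\noindent{\bf Keywords:} Surface group, Hyperbolic tessellation, Density of states, Subordination.\\
{\bf AMS Subject Classification (2020):} 47A10, 46L54, 05C63, 60B15.

\tableofcontents

\section{Introduction}

A first question about a periodic operator on an infinite graph is the type of its spectrum. The simplest graphs for which neither Fourier analysis nor a finite recursion answers it are the Cayley graphs of the surface groups
\begin{equation}\label{surface}
\Gamma_g=\bigl\langle a_1,b_1,\dots,a_g,b_g \;\big|\; [a_1,b_1]\cdots[a_g,b_g]\bigr\rangle,\qquad g\ge2 .
\end{equation}
They tile the hyperbolic plane by $4g$-gons, with $4g$ of them meeting at each vertex. The adjacency operator is
\begin{equation}\label{adjacency}
H=\sum_{i=1}^g\bigl(a_i+a_i^{-1}+b_i+b_i^{-1}\bigr)\qquad\text{on }\ell^2(\Gamma_g),
\end{equation}
and its \emph{density of states} $\mu$ is the spectral measure at any vertex.

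For $g=1$ the group is $\Z^2$, and the Fourier transform diagonalizes $H$. If instead the relation in \eqref{surface} is dropped, the graph becomes a tree. The Green function $\zeta$ of a branch then solves $-1/\zeta=z+(4g-1)\zeta$, which gives Kesten's density \cite{Kes}. Finite systems of algebraic equations govern all periodic Jacobi matrices on trees, and they exclude singular continuous spectrum \cite{Aom,FTS,KLW,ABS}. These recursions come from finite sets that cut the graph into infinite pieces. A surface group has no such sets.

Accordingly, much less is known about \eqref{adjacency}. It has no eigenvalues by a theorem of Linnell \cite{Lin}; see \cite{BSV} for a combinatorial approach, and \cite{KLPS} for finitely supported eigenfunctions on tessellations. Its norm has been estimated in \cite{BCCH} and in later works. Gou\"ezel and Lalley \cite{GL} determined the singularity of the Green function at the top of the spectrum, by methods that rely on positivity and do not apply inside the spectrum. Densities of states of hyperbolic tessellations have been computed numerically \cite{MV}, motivated by experiments \cite{KFH}. Whether $\mu$ is absolutely continuous has, to our knowledge, remained open. We do not know of an earlier proof that it has any absolutely continuous part. Symmetry alone cannot decide the question, since some Cayley graphs have pure point spectrum \cite{GZ}.

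In this paper we show that $\mu$ has a continuous density, which is real analytic where it does not vanish. We cut the surface along the curve $\gamma=[a_1,b_1]$ and split $H=H_1+H_2$ accordingly. The Green function restricted to the cyclic group generated by $\gamma$ is a convolution kernel, so its Fourier transform is a function $m$ on the circle. It satisfies
\begin{equation}\label{intro-eq}
-\frac1m=\omega_1+\omega_2-z,\qquad m=\E\bigl[(H_1-\omega_1)^{-1}\bigr]=\E\bigl[(H_2-\omega_2)^{-1}\bigr],
\end{equation}
where $\omega_1,\omega_2$ are functions on the circle with values in the upper half-plane, and $\E$ denotes restriction to the cyclic group. This is an instance of operator-valued subordination \cite{Voi,BMS}. When the unknowns in \eqref{intro-eq} are scalars, the regularity theory is due to Belinschi \cite{Bel}. Here they range over an infinite-dimensional space.

The idea that we use to treat \eqref{intro-eq} comes from the work of Ajanki, Erd\H{o}s and Kr\"uger \cite{AEK} on the quadratic vector equation $-1/m=z+Sm$. They observed that the imaginary part of that equation provides a positive supersolution for the operator $F=|m|S|m|$, so that $\norm F\le1$ however close $z$ is to the real axis. This bounds the solution. Since the linearized equation differs from $F$ by phases, it also gives stability in the bulk.

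We find the same structure in \eqref{intro-eq}. The new difficulty is that the kernels replacing $S$ depend on the unknown solution, so no lower bounds or irreducibility can be assumed for them. We derive substitutes in two ways. In Section~\ref{sec:properties} we read off lower bounds from single Fourier coefficients of the resolvent equation. In Section~\ref{sec:rank} we thread a magnetic flux through a handle of the surface and make it complex. Complexifying the flux goes back to Thomas \cite{Tho}; here it enters through a statement about von Neumann ranks. The a priori bounds and the stability of \eqref{intro-eq} follow in Sections~\ref{sec:bounds} and~\ref{sec:stability}. The examples are in Section~\ref{sec:examples}.

\section{Set-up and main results}

Let $\Gamma_1,\Gamma_2$ be countable groups with a common infinite cyclic subgroup $Z$, generated by $\gamma$. Let $\Gamma=\Gamma_1*_Z\Gamma_2$ be their amalgamated free product. We identify group elements with their left translation operators on $\ell^2(\Gamma)$, and study
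\begin{equation}\label{H}
H=H_1+H_2,\qquad H_j=\sum_{g\in\Gamma_j}h_j(g)\,g,\qquad h_j(g^{-1})=\overline{h_j(g)},
\end{equation}
where $h_j:\Gamma_j\to\C$ has finite support. For $j=1,2$ we assume:
\begin{itemize}
\item[\bf A1] \emph{Malnormality.} $gZg^{-1}\cap Z=\{e\}$ for all $g\in\Gamma_j\setminus Z$.
\item[\bf A2] \emph{Extremal hopping.} There is a homomorphism $\chi_j:\Gamma_j\to\Z$ that vanishes on $Z$, and whose maximum over $\supp h_j$ is positive and attained at exactly one element $s_j$.
\item[\bf A3] \emph{Freeness.} The elements $\gamma$ and $s_j\gamma s_j^{-1}$ freely generate a free group.
\end{itemize}
A condition like {\bf A2} is used in \cite{BSV} to exclude atoms. Let $\mu$ be the spectral measure of $H$ at $\delta_e$.

\begin{theorem}[Regularity of density of states]\label{thm:main}
Assume {\bf A1--3}. Then:
\begin{itemize}
\item[(i)] The measure $\mu$ has a bounded Lebesgue density $\rho$, and the spectrum of $H$ is purely absolutely continuous.
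\item[(ii)] The density $\rho$ can be chosen continuous on $\R$. It is then real analytic on the open set $\{\rho>0\}$.
\end{itemize}
\end{theorem}

\begin{corollary}[Surface groups and tessellations]\label{cor:main}
The conclusions of Theorem~\ref{thm:main} hold for:
\begin{itemize}
\item[(i)] the operator $\sum_{i=1}^g(\lambda_ia_i+\bar\lambda_ia_i^{-1}+\nu_ib_i+\bar\nu_ib_i^{-1})$ on $\ell^2(\Gamma_g)$, for every $g\ge2$ and all $\lambda_i,\nu_i\in\C\setminus\{0\}$;
\item[(ii)] the adjacency operator of the tessellation of the hyperbolic plane by regular $p$-gons with vertex degree $q$, whenever $q\ge8$ and $q$ divides $p$.
\end{itemize}
\end{corollary}

Part (i) covers \eqref{adjacency} and every symmetric random walk whose steps are the standard generators and their inverses.

\begin{remark}[Scope]
The splitting \eqref{H} is essential to the proof. We do not treat arbitrary generating sets of $\Gamma_g$, or all tessellations $\{p,q\}$. We also make no claim about the zeros of $\rho$ inside the spectrum. Some of our constants come from compactness arguments and are not effective.
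\end{remark}

\begin{convention}[Comparison relations]
The spectral parameter $z$ lies in the upper half-plane $\Cp$, and $\eta:=\Im z$. Unless stated otherwise, $|z|\le\norm H+1$. We write $f\lesssim f'$ if $f\le Cf'$, where $C$ may depend on the groups and on $h_1,h_2$, but not on $z$. Further dependencies are declared where they occur. We set $j':=3-j$. Pointwise statements about functions on the circle hold almost everywhere for each fixed $z$.
\end{convention}

\subsection{Outline of proofs}

\noindent{\scshape Operator $F$:} Malnormality turns the part of $(H_j-\omega_j)^{-1}$ that lies off $Z$ into a kernel on the two-dimensional torus. Its squared modulus, divided by $|m(x)||m(y)|$, defines an integral operator $F_j$. The imaginary part of \eqref{intro-eq} shows that $F_j$ has norm at most one on the set where $\Im\omega_j\ge\Im\omega_{j'}$.

\medskip\noindent{\scshape Bound on the density:} We prove that $\Im m$ is at least a constant times its average on a fixed fraction of the circle. If that average were large, the bound on $F_j$ would force one of the operators $H_j-\omega_j$ to have an approximate kernel of positive von Neumann dimension. The flux argument excludes this for every function $\omega_j$.

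\medskip\noindent{\scshape Stability in the bulk:} If the average of $\Im m$ is bounded below, the flux argument also bounds both $\Im\omega_j$ from below, uniformly on the circle. It then shows that the phases in the linearized equation cannot align. The linearization is therefore a strict contraction, and the solution continues analytically across the real axis.

\section{Vector equation and operator $F$}

Let $\MM_j$ be the von Neumann algebra generated by $\Gamma_j$, with trace $\tau(X)=\langle\delta_e,X\delta_e\rangle$ and norms $\norm X_p=\tau(|X|^p)^{1/p}$. The von Neumann algebra $\BB$ generated by $Z$ is identified with $L^\infty(\T)$ through $\gamma\mapsto e^{\mathrm ix}$. We write $\dd x$ for the normalized Haar measure on $\T=\R/2\pi\Z$, $|A|$ for the measure of a set, and $\avg f=\int f\,\dd x=\tau(f)$. The trace preserving conditional expectation $\E$ onto $\BB$ keeps the terms of $X=\sum_gX(g)g$ with $g\in Z$. We put $X^\circ:=X-\E X$.

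\subsection{Kernels}

Choose a representative $g$ in each double coset $ZgZ\ne Z$ of $\Gamma_j$. By {\bf A1} the map $(k,l)\mapsto\gamma^kg\gamma^l$ is injective. For $X\in\MM_j$ define
\[
\widehat X(x,y):=\Bigl(\sum_{k,l\in\Z}X(\gamma^kg\gamma^l)\,e^{\mathrm i(kx+ly)}\Bigr)_g,\qquad \kappa_X(x,y):=\norm{\widehat X(x,y)}_{\ell^2}^2 .
\]
By Plancherel's theorem, $X^\circ\mapsto\widehat X$ is an $L^2$-isometry into $L^2(\T^2;\ell^2)$. For $f,f'\in\BB$ it sends $fX^\circ f'$ to $f(x)\widehat X(x,y)f'(y)$. This is the familiar bimodule structure associated with a malnormal subgroup, cf.\ \cite{SS}.

\begin{lemma}[Kernel calculus]\label{lem:kernel}
Let $X,W\in\MM_j$, $f\in\BB$ and $g\in\Gamma_j\setminus Z$. Then
\begin{align}
\E[(W^\circ)^*fX^\circ](y)&=\int\bigl\langle\widehat W(x,y),\widehat X(x,y)\bigr\rangle f(x)\,\dd x,\label{k1}\\
\E[X^\circ f(X^\circ)^*](x)&=\int\kappa_X(x,y)f(y)\,\dd y,\label{k2}\\
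\bigl|\E[gfX](y)\bigr|&\le\int|f(x)|\,\kappa_X(x,y)^{1/2}\,\dd x.\label{k3}
\end{align}
\end{lemma}

\begin{proof}
For \eqref{k1} and \eqref{k2}, multiply by an arbitrary $f'\in\BB$, take the trace and use the isometry. For \eqref{k3}, note that $\E[gf\,\E X]=0$ and apply \eqref{k1} with $W=g^{-1}$, for which $\kappa_W\equiv1$.
\end{proof}

\subsection{Self-consistent equation and its imaginary part}

The algebras $\MM_1$ and $\MM_2$ are free with amalgamation over $\BB$, by the normal form for amalgamated products. We quote the subordination theorem for this situation, restricted to scalar spectral parameters.

\begin{theorem}[Subordination {\cite[Theorem 2.2]{BMS}}]
Let $m(z):=\E[(H-z)^{-1}]$. There are holomorphic functions $\omega_1,\omega_2:\Cp\to\BB$ with $\Im\omega_j(z)\ge\Im z$ such that, for $j=1,2$,
\begin{equation}\label{VE}
-\frac1m=\omega_1+\omega_2-z,\qquad m=\E R_j,\qquad\text{where }R_j:=(H_j-\omega_j)^{-1}.
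\end{equation}
\end{theorem}

The average $\avg{m(z)}$ is the Stieltjes transform of $\mu$. We set
\[
v_j:=\Im\omega_j,\qquad\kappa_j:=\kappa_{R_j},\qquad F_j(x,y):=\frac{\kappa_j(x,y)}{|m(x)||m(y)|}.
\]
The first equation in \eqref{VE} gives $\Im m=|m|^2(v_1+v_2-\eta)$.

\begin{lemma}[Operator $F$]\label{lem:F}
We have
\begin{equation}\label{ward0}
\E[(R_j^\circ)^*v_jR_j^\circ]=\E[R_j^\circ v_j(R_j^\circ)^*]=|m|^2(v_{j'}-\eta).
\end{equation}
In particular,
\begin{equation}\label{ward}
\int\kappa_j(x,y)v_j(x)\,\dd x\le|m(y)|^2v_{j'}(y),\qquad\int\kappa_j(x,y)v_j(y)\,\dd y\le|m(x)|^2v_{j'}(x).
\end{equation}
The kernel $F_j$ defines an operator of norm at most one on $L^2(\T_j)$, where $\T_j:=\{v_{j'}\le v_j\}$.
\end{lemma}

\begin{proof}
Apply $\E$ to the identities $\Im R_j=R_j^*v_jR_j=R_jv_jR_j^*$ and insert $R_j=m+R_j^\circ$. The mixed terms vanish, so both expectations in \eqref{ward0} equal $\Im m-|m|^2v_j$. This proves \eqref{ward0}, and Lemma~\ref{lem:kernel} gives \eqref{ward}.

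With $u_j:=|m|v_j$, the bounds \eqref{ward} say that $F_j$ and its transpose map $u_j$ to functions bounded by $u_{j'}$. On $\T_j$ we have $u_{j'}\le u_j$, so the Schur test applies.
\end{proof}

\section{Properties of solution}\label{sec:properties}

The bounds \eqref{ward} control $\kappa_j$ from above. The next lemma controls it from below.

\begin{lemma}[Constraints on solution]\label{lem:constraints}
For $j=1,2$,
\begin{align}
|m(y)|&\lesssim\int\bigl(1+|\omega_j(x)|\bigr)\,\kappa_j(x,y)^{1/2}\,\dd x,\label{LB}\\
|m(y)|\,\bigl|\omega_{j'}(y)-z+(\E H_j)(y)\bigr|&\lesssim\int\kappa_j(x,y)^{1/2}\,\dd x.\label{UB}
\end{align}
\end{lemma}

\begin{proof}
Multiply $(H_j-\omega_j)R_j=1$ from the left by $s_j^{-1}$ and apply $\E$. Since $s_j\notin Z$, this gives
\[
h_j(s_j)\,m=\E[s_j^{-1}\omega_jR_j]-\sum_{g\ne s_j}h_j(g)\,\E[s_j^{-1}gR_j].
\]
If $g\in\supp h_j\setminus\{s_j\}$, then $\chi_j(s_j^{-1}g)<0$, so $s_j^{-1}g\notin Z$. Hence \eqref{k3} applies to every term on the right, and \eqref{LB} follows.

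Applying $\E$ directly to $(H_j-\omega_j)R_j=1$ and using \eqref{VE}, we get
\[
\sum_{g\notin Z}h_j(g)\,\E[gR_j]=1+(\omega_j-\E H_j)\,m=(z-\omega_{j'}-\E H_j)\,m .
\]
Now \eqref{k3} gives \eqref{UB}.
\end{proof}

Combining these constraints with the two inequalities in \eqref{ward} shows that neither $\Im m$ nor $1/v_j$ can concentrate on a small set. Define
\[
w_j:=|m|\,v_j^{1/2},\qquad I=I(z):=\avg{1/v_1}+\avg{1/v_2}.
\]
Since $v_j\ge\eta$, we have $\Im m\le w_1^2+w_2^2\le2\Im m$.

\begin{proposition}[Flatness]\label{prop:flat}
There is a constant $c_0>0$, independent of $z$, such that:
\begin{itemize}
\item[(i)] $\bigl|\{\Im m\ge c_0\avg{\Im m}\}\bigr|\ge c_0$, and $\norm{\omega_{j'}w_j}_1\lesssim\avg{\Im m}^{1/2}$.
\item[(ii)] $1+|\omega_j|^2\lesssim I\,v_j$ for $j=1,2$. In particular, $v_j\gtrsim1/I$ and $|\omega_j|\lesssim I$.
\item[(iii)] For at least one $j$, the set $\{v_j\le4/I\}$ has measure at least $c_0$. On this set $|\omega_j|\lesssim1$.
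\end{itemize}
\end{proposition}

\begin{proof}
(i) Let $f\ge0$. Minkowski's integral inequality and the second bound in \eqref{ward} give
\[
\Bigl\lVert v_j(y)^{1/2}\int f(x)\,\kappa_j(x,y)^{1/2}\,\dd x\Bigr\rVert_{L^2(\dd y)}\le\int f(x)\Bigl(\int\kappa_j(x,y)v_j(y)\,\dd y\Bigr)^{1/2}\dd x\le\avg{fw_{j'}} .
\]
We apply this to \eqref{LB} and \eqref{UB}, and obtain
\[
\norm{w_j}_2\lesssim\norm{w_{j'}}_1+\norm{\omega_jw_{j'}}_1,\qquad\norm{(\omega_{j'}-z+\E H_j)\,w_j}_2\lesssim\norm{w_{j'}}_1 .
\]
The second inequality implies $\norm{\omega_{j'}w_j}_1\lesssim\norm{w_1}_1+\norm{w_2}_1$, which proves the second claim of (i). Exchanging $j$ and $j'$ in this bound and inserting it into the first inequality, we find $\norm{w_j}_2\lesssim\norm{w_1}_1+\norm{w_2}_1$. Thus
\[
\avg{\Im m}^{1/2}\lesssim\avg{(\Im m)^{1/2}} .
\]
The first claim of (i) follows by applying to $f=(\Im m)^{1/2}$ the Paley--Zygmund inequality
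\begin{equation}\label{PZ}
\bigl|\{f\ge\avg f/2\}\bigr|\ge\frac{\avg f^2}{4\avg{f^2}} .
\end{equation}

(ii) Use the Cauchy--Schwarz inequality and the first bound in \eqref{ward} on the right hand sides of \eqref{LB} and \eqref{UB}. After division by $|m(y)|^2$ this yields
\[
1\lesssim v_{j'}\,\Bigl\langle\frac{1+|\omega_j|^2}{v_j}\Bigr\rangle,\qquad|\omega_{j'}|^2\lesssim1+v_{j'}\,I .
\]
Dividing the second inequality by $v_{j'}$ and averaging shows that $\avg{(1+|\omega_j|^2)/v_j}\lesssim I$ for both values of $j$. The first inequality then gives $1\lesssim v_{j'}I$, and the main bound in (ii) follows. The bound on $|\omega_j|$ uses $v_j\le|\omega_j|$.

(iii) Choose $j$ with $\avg{1/v_j}\ge I/2$. By (ii) we have $1/v_j\lesssim I$, so \eqref{PZ} with $f=1/v_j$ gives the bound on the measure. The bound on $\omega_j$ follows from (ii).
\end{proof}

\section{Complex flux and rank estimates}\label{sec:rank}

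In this section $j$ is fixed. We omit it from $\MM_j,H_j,h_j,\chi_j,s_j$, and we set $d:=\chi(s)>0$.

We need statements that are uniform over all functions $\omega$ on the circle, and we formulate them in an ultrapower. Fix a free ultrafilter $\UU$ on $\mathbb N$. The tracial ultrapower $\MM^\UU$ consists of the norm bounded sequences in $\MM$, modulo those with $\lim_\UU\norm{X_n}_2=0$. It is a von Neumann algebra with faithful normal trace $\tau=\lim_\UU\tau$. It contains $\MM$ and the abelian von Neumann algebra $\BB^\UU$, see \cite[Appendix A]{SS}.

For a square matrix $X$ over $\MM^\UU$, let $\rk X$ be the trace of its support projection, normalized so that the $k\times k$ identity has rank $k$. The usual rules for ranks and dimensions apply \cite{Luc}.

By {\bf A3} the algebras $\BB$ and $s\BB s^{-1}$ are free. Centred elements of an ultrapower are represented by centred sequences, so
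\begin{equation}\label{free}
\BB^\UU\text{ and }s\BB^\UU s^{-1}\text{ are free}.
\end{equation}
For $|t|=1$, the map $g\mapsto t^{\chi(g)}g$ extends to a trace preserving automorphism of $\MM$. Acting termwise, it defines an automorphism $\theta_t$ of $\MM^\UU$ that fixes $\BB^\UU$ pointwise. Put
\[
H(t):=\sum_gh(g)\,t^{\chi(g)}g,\qquad t\in\C\setminus\{0\}.
\]
Then $H(t)=\theta_t(H)$ for $|t|=1$. Moreover, $t^dH(t)$ is a polynomial of degree $2d$ with leading coefficient $h(s)s$. The following lemma, proved in the appendix, transfers rank bounds from the unit circle to other values of $t$.

\begin{lemma}[Rank of polynomial families]\label{lem:poly}
Let $T(t)=\sum_{k=0}^nT_kt^k$, where the $T_k$ are square matrices over $\MM^\UU$. If $\rk T(t)\le r$ for infinitely many $t\in\C$, then $\rk T(t)\le r$ for all $t\in\C$, and $\rk T_n\le r$.
\end{lemma}

An arbitrary sequence $\omega^{(n)}\in\BB$, bounded or not, defines the following elements of $\MM^\UU$:
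\begin{equation}\label{L}
\beta:=\bigl((1+|\omega^{(n)}|^2)^{-1/2}\bigr)_n,\qquad\alpha:=\bigl(\omega^{(n)}(1+|\omega^{(n)}|^2)^{-1/2}\bigr)_n,\qquad L:=\beta H-\alpha .
\end{equation}
They satisfy $|\alpha|^2+\beta^2=1$. Let $P\in\BB^\UU$ be the support projection of $\beta$.

\begin{proposition}[Unique continuation]\label{prop:UC}
Let $A,D\in\BB^\UU$ be projections with $\tau(A)=\tau(D)$ and $A\le P$. If $\Psi\in\MM^\UU$ satisfies $A\Psi=0$ and $(1-D)L\Psi=0$, then $\Psi=0$.
\end{proposition}

\begin{proof}
Define the projections
\[
N:=(1-D)(1-P),\qquad P_1:=1-D-N,\qquad P_2:=1-A-N .
\]
Then $P_1\le P$ and $\tau(P_1)=\tau(P_2)$. Since $N\beta=0$ and $|\alpha|N=N$, the equation $NL\Psi=0$ gives $N\Psi=0$. Hence $\Psi=P_2\Psi$ and $P_1LP_2\Psi=0$. It suffices to prove that $\rk(P_1LP_2)=\tau(P_2)$.

For $|t|=1$ the polynomial $T(t):=t^dP_1(\beta H(t)-\alpha)P_2$ equals $t^d\theta_t(P_1LP_2)$, so it has the same rank as $P_1LP_2$. Its leading coefficient is $h(s)\beta P_1sP_2$, and $\beta$ is injective on $\ran P_1$. Lemma~\ref{lem:poly} therefore gives
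\[
\rk(P_1LP_2)\ge\rk(P_1sP_2)=\tau(P_2)-\tau\bigl((1-P_1)\wedge sP_2s^{-1}\bigr).
\]
Two free projections $Q,Q'$ satisfy $\tau(Q\wedge Q')=\max\{0,\tau(Q)+\tau(Q')-1\}$, see \cite[Section 3.6]{VDN}. By \eqref{free} and $\tau(P_1)=\tau(P_2)$, the last trace vanishes.
\end{proof}

For $X\in\MM$ and $K>0$, let $n_X(K):=\tau\bigl(\one_{(K,\infty)}(|X|)\bigr)$. We will use the standard properties $n_{X^*}=n_X$ and
\begin{equation}\label{sing}
n_{WXW'+W''}\bigl(\norm W\norm{W'}K+\norm{W''}\bigr)\le n_X(K)\qquad(W,W'\ne0),
\end{equation}
see \cite{FK}.

\begin{corollary}[Tails of resolvents]\label{cor:tail}
There is a function $\eps(K)$ with $\eps(K)\to0$ as $K\to\infty$, such that $n_{(H-\omega)^{-1}}(K)\le\eps(K)$ for every $\omega\in\BB$ for which $H-\omega$ is invertible.
\end{corollary}

\begin{proof}
Otherwise there are $\omega^{(n)}\in\BB$ and projections $Q_n\in\MM$ with $\inf_n\tau(Q_n)>0$ and $\norm{(H-\omega^{(n)})Q_n}\le1/n$. Then $Q=(Q_n)_n$ is non-zero and $LQ=0$. This contradicts Proposition~\ref{prop:UC} with $A=D=0$.
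\end{proof}

\section{Uniform bounds}\label{sec:bounds}

We restore the index $j$, and choose a function $\eps(K)$ that satisfies Corollary~\ref{cor:tail} for both of its values.

\subsection{Bound on the density}

A conditional expectation can be large even when the operator is large only on a subspace of small dimension. The bound on $F_j$ rules this out for $m=\E R_j$.

\begin{lemma}[Tails of solution]\label{lem:tailm}
For all $K>0$ we have $\bigl|\{|m|\ge K\}\bigr|\le16\,\eps(K/2)$.
\end{lemma}

\begin{proof}
Put $\Omega:=\{|m|\ge K\}\cap\T_j$, and suppose that $|\Omega|>0$. Let $f:=\one_\Omega|m|^{-1/2}$ and $X:=fR_jf$. Then $|\E X|=\one_\Omega$. Hence $\norm X_1\ge|\Omega|$, and by Lemma~\ref{lem:F},
\[
\norm X_2^2=|\Omega|+\iint_{\Omega\times\Omega}F_j(x,y)\,\dd x\,\dd y\le2|\Omega| .
\]
The support projection of $X$ has trace at most $|\Omega|$. Splitting the spectrum of $|X|$ at $1/2$ gives
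\[
|\Omega|\le\norm X_1\le\tfrac12|\Omega|+n_X(1/2)^{1/2}\,(2|\Omega|)^{1/2},
\]
so $n_X(1/2)\ge|\Omega|/8$. Since $\norm f^2\le1/K$, the bound \eqref{sing} gives $n_X(1/2)\le n_{R_j}(K/2)\le\eps(K/2)$. We sum over $j$ and use $\T_1\cup\T_2=\T$.
\end{proof}

\begin{proof}[Proof of part (i) of Theorem~\ref{thm:main}]
Proposition~\ref{prop:flat}(i), the inequality $|m|\ge\Im m$ and Lemma~\ref{lem:tailm} give $c_0\le16\,\eps(c_0\avg{\Im m}/2)$. Since $\eps(K)\to0$, we conclude that
\begin{equation}\label{bounded}
\avg{\Im m(z)}\lesssim1 .
\end{equation}
For $|z|>\norm H+1$ this bound is trivial. By Stieltjes inversion $\mu$ has a bounded density. Right translations commute with $H$, so every basis vector $\delta_g$ has the spectral measure $\mu$. Thus the spectrum is purely absolutely continuous.
\end{proof}

\subsection{Bounds in the bulk}

The next lemma replaces the irreducibility assumption of \cite{AEK}. We consider sequences $z_n$ of spectral parameters, and suppress the index $n$ on $m,\omega_j,v_j$ and $R_j$.

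\begin{lemma}[Propagation of smallness]\label{lem:prop}
Let $A_n,D_n\subset\T$ be measurable sets such that
\[
\sup_n\norm{\one_{A_n}\omega_j}<\infty,\qquad\sup_n\norm{\one_{D_n}\omega_{j'}}<\infty,\qquad\inf_n|D_n|>0 .
\]
If $\avg{\one_{D_n}v_{j'}}\to0$, then $\avg{\one_{A_n}v_j}\to0$.
\end{lemma}

\begin{proof}
Suppose not. The constants in this proof may depend on the sequences, but not on $n$. Since $v_j$ is bounded on $A_n$, we can pass to a subsequence and shrink $A_n$ so that $|A_n|\gtrsim1$ and $v_j\gtrsim1$ on $A_n$. By Lemma~\ref{lem:tailm} we can shrink $D_n$ so that $|m|\lesssim1$ on $D_n$, keeping $|D_n|\gtrsim1$. Shrinking both sets once more, we make them disjoint, with $|A_n|=|D_n|=\delta$ for some fixed $\delta>0$.

Let $\psi_n:=R_jm^{-1}\one_{D_n}$. As the two sets are disjoint, $\one_{A_n}\psi_n=\one_{A_n}R_j^\circ m^{-1}\one_{D_n}$. The first bound in \eqref{ward} gives
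\begin{equation}\label{small}
\norm{\one_{A_n}\psi_n}_2^2=\int_{D_n}\int_{A_n}\frac{\kappa_j(x,y)}{|m(y)|^2}\,\dd x\,\dd y\lesssim\avg{\one_{D_n}v_{j'}}\to0 .
\end{equation}
By \eqref{VE} we can write
\[
\psi_n=\one_{D_n}+R_j\,(z_n-\omega_{j'}-H_j)\one_{D_n},
\]
and the factor to the right of $R_j$ is bounded uniformly in $n$. By \eqref{sing} and Corollary~\ref{cor:tail} there is $K$ with $n_{\psi_n}(K)\le\delta/2$ for all $n$. The support projection of $\psi_n$ lies below $\one_{D_n}$. Therefore
\[
Q_n:=\one_{D_n}-\one_{(K,\infty)}(|\psi_n|)
\]
is a projection with $Q_n\le\one_{D_n}$, $\tau(Q_n)\ge\delta/2$ and $\norm{\psi_nQ_n}\le K$.

Define $\Psi:=(\psi_nQ_n)_n$, $A:=(\one_{A_n})_n$ and $D:=(\one_{D_n})_n$ in $\MM_j^\UU$. Let $L$ be given by \eqref{L} with $\omega^{(n)}=\omega_j(z_n)$. Then $A\le P$, because $\omega_j$ is bounded on $A_n$. Also $A\Psi=0$ by \eqref{small}. The element $L\Psi$ is represented by the sequence
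\[
f_nQ_n,\qquad f_n:=\frac{\one_{D_n}}{m\,(1+|\omega_j|^2)^{1/2}},
\]
so $(1-D)L\Psi=0$. Proposition~\ref{prop:UC} implies $\Psi=0$.

On $D_n$, however, $1/|m|=|\omega_j+\omega_{j'}-z_n|$ is bounded below by a positive constant, and also by $|\omega_j|-C$. Hence $|f_n|\gtrsim1$ on $D_n$, and $\norm{f_nQ_n}_2^2\gtrsim\tau(Q_n)\ge\delta/2$. Thus $L\Psi\ne0$, a contradiction.
\end{proof}

\begin{proposition}[Bounds in the bulk]\label{prop:bulk}
Let $\delta>0$. If $\avg{\Im m(z)}\ge\delta$, then
\begin{equation}\label{bulk}
v_j\gtrsim1,\qquad|\omega_j|\lesssim1,\qquad1\lesssim|m|\lesssim1,\qquad\norm{R_j}\lesssim1,
\end{equation}
with constants that may depend on $\delta$.
\end{proposition}

\begin{proof}
It suffices to prove that $I\lesssim1$. The first two bounds then follow from Proposition~\ref{prop:flat}(ii). The other two follow from these and \eqref{VE}.

Suppose that $\avg{\Im m(z_n)}\ge\delta$ and $I(z_n)\to\infty$. By Proposition~\ref{prop:flat}(i) the set $\{\Im m\ge c_0\delta\}$ has measure at least $c_0$. Remove from it the points where $|m|$, $|\omega_2|w_1$ or $|\omega_1|w_2$ exceeds a large constant. Lemma~\ref{lem:tailm}, Proposition~\ref{prop:flat}(i), \eqref{bounded} and Markov's inequality show that the remaining set $A_n$ can be taken to have measure at least $c_0/2$.

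At each point of $A_n$ we have $w_j^2\ge c_0\delta/2$ for at least one $j$, so the corresponding $\omega_{j'}$ is bounded there. Since $|m|\ge c_0\delta$, the equation \eqref{VE} then bounds $\omega_j$ as well. Thus
\begin{equation}\label{An}
|\omega_1|+|\omega_2|\lesssim1,\qquad v_1+v_2\ge\frac{\Im m}{|m|^2}\gtrsim1\qquad\text{on }A_n .
\end{equation}

By Proposition~\ref{prop:flat}(iii), along a subsequence there are a fixed index $k$ and sets $D_n$ of measure at least $c_0$, on which $\omega_k$ is bounded and $v_k\le4/I(z_n)$. Lemma~\ref{lem:prop} gives $\avg{\one_{A_n}v_{k'}}\to0$. We apply the lemma a second time, with $A_n$ playing both roles, and get $\avg{\one_{A_n}v_k}\to0$. This contradicts \eqref{An}.
\end{proof}

\section{Stability and regularity of solution}\label{sec:stability}

For $\omega\in\BB$ with $\operatorname{ess\,inf}\Im\omega>0$, let
\[
\Phi_j(\omega):=-\frac1{\E[(H_j-\omega)^{-1}]}-\omega .
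\]
Then \eqref{VE} reads $\omega_{j'}=z+\Phi_j(\omega_j)$. The derivative of $\Phi_j$ at $\omega_j$ is
\[
D\Phi_j[f]=m^{-2}\,\E[R_jfR_j]-f=m^{-2}\,\E[R_j^\circ fR_j^\circ].
\]
We rescale it by the imaginary parts and define
\[
S_j\phi:=\frac{D\Phi_j[v_j\phi]}{v_{j'}},\qquad p_{j,y}(\dd x):=\frac{\kappa_j(x,y)\,v_j(x)}{|m(y)|^2\,v_{j'}(y)}\,\dd x .
\]
By \eqref{ward} the measure $p_{j,y}$ has mass at most one. Use \eqref{k1} with $W=R_j^*$ and $X=R_j$, followed by the Cauchy--Schwarz inequality. The factor containing $W$ is bounded by \eqref{ward0}, and we obtain
\begin{equation}\label{contr}
|(S_j\phi)(y)|^2\le\int|\phi(x)|^2\,p_{j,y}(\dd x).
\end{equation}
Thus $S_j$ is a contraction on $\BB$. We now show that the bound $|S_j\phi|\le\norm\phi$ can be nearly attained only on a small set.

\begin{lemma}[Phases do not align]\label{lem:phase}
For all $\delta,\eps>0$ there is $c\in(0,1)$ with the following property. If $\avg{\Im m(z)}\ge\delta$ and $\norm\phi\le1$, then $\bigl|\{|S_j\phi|>1-c\}\bigr|\le\eps$.
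\end{lemma}

\begin{proof}
Suppose not. Then there are $z_n$ with $\avg{\Im m(z_n)}\ge\delta$, functions $\phi_n$ with $\norm{\phi_n}\le1$, and sets $D_n$ of measure at least $\eps$ on which $|S_j\phi_n|\ge1-1/n$. Choose unitaries $\psi_n\in\BB$ with $\psi_n\,\E[R_j^\circ v_j\phi_nR_j^\circ]\ge0$. Expanding the square and using \eqref{ward0}, we get
\[
\bigl\lVert v_j^{1/2}\bigl(\phi_nR_j^\circ\psi_n-(R_j^\circ)^*\bigr)\one_{D_n}\bigr\rVert_2^2\le2\int_{D_n}|m|^2v_{j'}\,\bigl(1-|S_j\phi_n|\bigr)\,\dd y\to0 .
\]

By \eqref{bulk} all sequences involved are norm bounded, and $v_j$ is bounded below. We pass to $\MM_j^\UU$ and drop the indices $j$ and $n$. With $R=(H-\omega)^{-1}$ and $b:=\phi m\psi-\bar m\in\BB^\UU$, we have shown that
\begin{equation}\label{align}
(\phi R\psi-R^*-b)\,D=0,\qquad\tau(D)\ge\eps .
\end{equation}

Consider the matrix
\[
T(t):=\begin{pmatrix}H(t)-\omega&0&\psi D\\0&H(t)-\bar\omega&D\\\phi&-1&bD\end{pmatrix}.
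\]
When its first two diagonal entries are invertible, taking the Schur complement gives $\rk T(t)=2+\rk W(t)$, where
\[
W(t):=\bigl(\phi\,(H(t)-\omega)^{-1}\psi-(H(t)-\bar\omega)^{-1}-b\bigr)D .
\]
For $|t|=1$ we have $W(t)=\theta_t(W(1))=0$ by \eqref{align}. Lemma~\ref{lem:poly}, applied to $t^dT(t)$, shows that $\rk T(t)\le2$ for every $t\ne0$. For large $|t|$ the two diagonal entries are invertible, since $H(t)=t^d(h(s)s+O(1/|t|))$. Therefore
\[
0=W(t)=-bD+\frac{t^{-d}}{h(s)}\,(\phi s^{-1}\psi-s^{-1})D+O(|t|^{-d-1}).
\]
Hence $bD=0$ and $(s\phi s^{-1})\,\psi D=D$.

Taking the trace and using \eqref{free}, we find $\tau(\phi)\,\tau(\psi D)=\tau(D)$. Since $\norm\phi,\norm\psi\le1$ and $\tau(D)>0$, this forces $\phi$ to be a constant of modulus one, with $\phi\psi D=D$. Now \eqref{align} becomes $(R-R^*)D=0$. But $R-R^*=2\mathrm iR^*vR$ is invertible, so $D=0$. This is a contradiction.
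\end{proof}

\begin{proposition}[Stability in the bulk]\label{prop:stab}
For every $\delta>0$ there is $c>0$ such that $\avg{\Im m(z)}\ge\delta$ implies $\norm{S_2S_1}_{\BB\to\BB}\le1-c$.
\end{proposition}

\begin{proof}
Constants may depend on $\delta$. By \eqref{bulk} and \eqref{ward} we have $\int\kappa_2(x,y)\,\dd x\lesssim1$. For any measurable $\Omega\subset\T$, the bound \eqref{LB} therefore gives
\[
1\lesssim\int\kappa_2(x,y)^{1/2}\,\dd x\lesssim|\Omega|^{1/2}+p_{2,y}(\T\setminus\Omega)^{1/2}.
\]
Thus there are $\eps,c_1>0$ such that $p_{2,y}(\T\setminus\Omega)\ge c_1$ whenever $|\Omega|\le\eps$.

Let $c_2$ be the constant of Lemma~\ref{lem:phase} for this $\eps$. Given $\norm\phi\le1$, take $\Omega:=\{|S_1\phi|>1-c_2\}$. Then \eqref{contr} yields $|S_2S_1\phi|^2\le1-c_1c_2$.
\end{proof}

\begin{proof}[Proof of part (ii) of Theorem~\ref{thm:main}]
Fix $\delta>0$ and a point $z_0$ with $\avg{\Im m(z_0)}\ge\delta$. The function $\omega_1$ solves the fixed point equation
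\[
\omega=\Theta(z,\omega):=z+\Phi_2\bigl(z+\Phi_1(\omega)\bigr).
\]
Each $\Phi_j$ is holomorphic and bounded on sets of the form $\{\operatorname{ess\,inf}\Im\omega>c,\ \norm\omega<C\}$, because on such sets
\[
\Im\E[(H_j-\omega)^{-1}]\ge c\,(\norm{H_j}+C)^{-2}.
\]
By \eqref{bulk}, the map $\Theta$ is therefore holomorphic and bounded on a ball around $(z_0,\omega_1(z_0))$ in $\C\times\BB$. The radius and the bound depend on $\delta$, but not on $z_0$. At the centre we have $\partial_\omega\Theta=v_1S_2S_1v_1^{-1}$. By Proposition~\ref{prop:stab} and \eqref{bulk}, the operator $1-\partial_\omega\Theta$ has a uniformly bounded inverse there.

Cauchy's estimates and the implicit function theorem now give $r=r(\delta)>0$ and a holomorphic solution of $\omega=\Theta(z,\omega)$ on the disc $|z-z_0|<r$, with imaginary part bounded below. By local uniqueness it agrees with $\omega_1$ near $z_0$. Hence it agrees with $\omega_1$ on the whole intersection of the disc with $\Cp$. Consequently $\avg m=\tau((H_1-\omega_1)^{-1})$ extends holomorphically to the disc.

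Let $\lambda$ be a point of the spectrum. If $\limsup_{z\to\lambda}\avg{\Im m(z)}>0$, choose $\delta$ smaller than this number, and choose $z_0$ as above with $|z_0-\lambda|<r(\delta)$. Then $\avg m$ extends holomorphically to a neighbourhood of $\lambda$. In the remaining case, and also when $\lambda$ is outside the spectrum, $\avg{\Im m(z)}\to0$ as $z\to\lambda$. So the limit
\[
\rho(\lambda):=\frac1\pi\lim_{\Cp\ni z\to\lambda}\avg{\Im m(z)}
\]
exists at every $\lambda\in\R$. As the approach is unrestricted, $\rho$ is continuous. It is the density of $\mu$, and it is real analytic near every point where it is positive.
\end{proof}

\section{Examples}\label{sec:examples}

Both parts of Corollary~\ref{cor:main} come from the Fuchsian groups
\begin{equation}\label{fuchs}
\Gamma=\bigl\langle a_1,b_1,\dots,a_g,b_g,x_1,\dots,x_r\;\big|\;x_1^2,\dots,x_r^2,\ ([a_1,b_1]\cdots[a_g,b_g]\,x_1\cdots x_r)^k\bigr\rangle,
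\end{equation}
where $g\ge2$, $r\ge0$ and $k\ge1$.

\begin{lemma}[Splitting along a handle]\label{lem:ex}
Let $H=\sum h(u)u$ be self-adjoint, where $u$ runs over the generators in \eqref{fuchs} and their inverses. If $h(a_1)\ne0$ and $h(a_2)\ne0$, then $H$ has the form \eqref{H} and satisfies {\bf A1--3}.
\end{lemma}

\begin{proof}
Let $\Gamma_1$ be the free group on $a_1,b_1$. Let $\Gamma_2$ be the free product of the free group on $a_2,b_2,\dots,a_g,b_g$, the groups $\langle x_l\rangle\cong\Z/2\Z$, and a group $\langle y\rangle\cong\Z/k\Z$. Identifying
\[
\gamma=[a_1,b_1]\qquad\text{with}\qquad y\,\bigl([a_2,b_2]\cdots[a_g,b_g]\,x_1\cdots x_r\bigr)^{-1}
\]
gives $\Gamma=\Gamma_1*_Z\Gamma_2$, and $H$ splits accordingly. Taking for $\chi_j$ the exponent sum of $a_j$, we obtain {\bf A2} with $s_j=a_j$.

Let $\pi_j$ be the projection of $\Gamma_j$ onto the free group on its letters $a_i,b_i$, which kills $y$ and the $x_l$. The word $\pi_j(\gamma)$ is cyclically reduced and contains the letter $a_j$ exactly once. So it is not a proper power, and it generates a malnormal subgroup of the free group. This subgroup does not contain $a_j$. Therefore $\pi_j(\gamma)$ and $a_j\pi_j(\gamma)a_j^{-1}$ do not commute, and hence they freely generate a free group. The same then holds for $\gamma$ and $a_j\gamma a_j^{-1}$, which is {\bf A3}.

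Finally, suppose that $u\gamma^nu^{-1}=\gamma^{n'}$ with $u\in\Gamma_j$ and $n\ne0$. Applying $\pi_j$ shows that $n'=n$. In a free product of cyclic groups, the centralizer of an element of infinite order is infinite cyclic. The centralizer of $\gamma^n$ contains $\gamma$, which is not a proper power, so it equals $Z$. Thus $u\in Z$, and {\bf A1} holds.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
For part (i), take $r=0$ and $k=1$ in \eqref{fuchs}.

For part (ii), take a regular hyperbolic $q$-gon with angles $2\pi/p$. Pair eight consecutive sides by the standard pattern for two handles. Pair each remaining side with itself by the half-turn about its midpoint. All vertices lie in one cycle, whose angle sum is $2\pi q/p$. By Poincar\'e's polygon theorem \cite{Bea}, the side pairings generate the group \eqref{fuchs} with $g=2$, $r=q-8$ and $k=p/q$. This group acts simply transitively on the tiles. Its Cayley graph is therefore the dual tessellation, which has $p$-gonal faces and vertex degree $q$. Lemma~\ref{lem:ex} and Theorem~\ref{thm:main} apply.
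\end{proof}

\appendix
\section{Proof of auxiliary result in Section~\ref{sec:rank}}

\begin{proof}[Proof of Lemma~\ref{lem:poly}]
We may assume that $n\ge1$. It suffices to prove that $\rk T_0\le r$. Indeed, we can then apply this to the polynomials $T(t_0+t)$ and $t^nT(1/t)$.

Let $\ell$ be the size of the matrices, acting on $\mathcal H:=L^2(\MM^\UU)^\ell$. Let $Q$ be the support projection of $T_0$, and suppose that $\rk T_0=r+\delta$ with $\delta>0$. Choose distinct non-zero numbers $t_1,\dots,t_J$ with $\rk T(t_i)\le r$. Each of the modules $V_i:=\ker T(t_i)\cap\ran Q$ has dimension at least $\delta$. We claim that the module map
\[
V_1\oplus\dots\oplus V_J\to\mathcal H^n,\qquad(\xi_i)_i\mapsto(\sigma_0,\dots,\sigma_{n-1}),\qquad\sigma_k:=\sum_it_i^k\xi_i,
\]
is injective.

Multiplying $T(t_i)\xi_i=0$ by $t_i^k$ and summing over $i$ gives
\[
T_0\sigma_k+T_1\sigma_{k+1}+\dots+T_n\sigma_{k+n}=0,\qquad k\in\Z .
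\]
Each $\sigma_k$ lies in $\ran Q$, where $T_0$ is injective. If $\sigma_0=\dots=\sigma_{n-1}=0$, downward induction therefore shows that $\sigma_k=0$ for all $k\le0$. The Vandermonde matrix of the numbers $1/t_i$ is invertible, so all $\xi_i$ vanish. This proves the claim.

Comparing dimensions gives $J\delta\le n\ell$. Since $J$ is arbitrary, this is impossible.
\end{proof}

\end{document}
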